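\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{decl}[thm]{Declaration}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}\newcommand{\ol}{\overline}
\newcommand{\id}{\mathrm{id}}\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\FP}{\operatorname{FPdim}}\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Autb}{\operatorname{Aut}^{\mathrm{br}}}
\newcommand{\Spec}{\operatorname{Spec}}\newcommand{\Spf}{\operatorname{Spf}}
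\newcommand{\Proj}{\operatorname{Proj}}\newcommand{\Corr}{\operatorname{Corr}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\HH}{\mathrm{HH}}
\newcommand{\sst}{\mathrm{ss}}

\begin{document}

\begin{center}
{\Large\bf MODULI OF CORRESPONDENCES\\[.5em] OF BRAIDED TENSOR CATEGORIES}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}{\bf Abstract}\\[1mm]
Without semisimplicity, commutative algebras in a braided tensor category can vary continuously. We prove that the connected exact commutative algebras in any braided finite tensor category are the points of a projective scheme. This holds in every characteristic, and for families of categories over a base ring. The same follows for the correspondences between two such categories, and for the indecomposable exact module categories over any finite tensor category. As consequences, Witt equivalence is preserved under specialisation, and a completely anisotropic category has only finitely many braided autoequivalences. If it is also non-degenerate, it has only finitely many indecomposable exact module categories and, in characteristic zero, satisfies $\Ext^2(\one,\one)=0$.
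\end{quote}

\tableofcontents

\section{Introduction}

This paper is about the set of all correspondences between two braided tensor categories that are finite, but not necessarily semisimple. There are two main results. Theorem \ref{thm:moduli} makes this set into a projective scheme, and Theorem \ref{thm:rigid} deduces that anisotropic categories have strong rigidity properties. A piece of linear algebra shows what to expect.

\subsection{Correspondences}

Let $W$ be a symplectic vector space and $\ol W$ the same space with the opposite form. The graph of an element of $\mathrm{Sp}(W)$ is a Lagrangian subspace of $W\oplus\ol W$. A one-parameter subgroup of $\mathrm{Sp}(W)$ has no limit in the group, but its graphs do converge, because the Lagrangian Grassmannian is projective. The limit is a linear correspondence. It consists of two isotropic subspaces $E,E'\subset W$ and an isomorphism $E^\perp/E\cong E'^\perp/E'$.

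Fr\"ohlich, Fuchs, Runkel and Schweigert \cite{FFRS} developed the analogue of such correspondences for ribbon categories. Isotropic subspaces become commutative algebras $A$, and the reduction $E^\perp/E$ becomes the category $\cC_A^\loc$ of local modules. A graph becomes an algebra in $\cC\boxtimes\ol\cC$ whose category of local modules is trivial. For semisimple modular categories over $\mathbb C$, the algebras in $\cC\boxtimes\ol\cD$ with this property classify the full conformal field theories with left and right chiral data $\cC$ and $\cD$. There are finitely many of them, by Ocneanu rigidity \cite{ENO}.

Once semisimplicity is dropped, finiteness fails \cite{EO}, and one has to ask what kind of space the correspondences form. We show that the linear picture holds in general. The space is always projective, and equivalences degenerate to correspondences.

\subsection{Exact algebras and their moduli}

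The special Frobenius algebras of \cite{FFRS} are too restrictive in the non-semisimple setting. The appropriate replacement are \emph{exact} algebras. Theorem \ref{thm:moduli} associates to every braided finite tensor category $\cC$ a projective scheme $M(\cC)$, whose points are the isomorphism classes of connected exact commutative algebras in $\cC$. In particular, every family of such algebras over a punctured curve has a unique limit, and the limit is again connected and exact.

The proof rests on one observation. In a commutative algebra, the part of positive degree of any multiplicative filtration generates a nilpotent ideal. This implies that, in the sense of geometric invariant theory,
\begin{equation}\label{eq:slogan}
\text{semistable}\iff\text{stable}\iff\text{exact}.
\end{equation}

Applied to $\cC\boxtimes\ol\cD$, the theorem gives a projective scheme $\Corr(\cC,\cD)$ of correspondences, in which the braided equivalences form an open subset. Applied to a Drinfeld centre, it shows that the indecomposable exact module categories over an arbitrary finite tensor category form a projective scheme (Corollary \ref{cor:modcat}).

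The construction also works over a base ring. Correspondences therefore survive degeneration of the categories and reduction modulo $p$, and so does Witt equivalence (Corollary \ref{cor:special}).

\subsection{Anisotropic categories}

A category $\cC$ is \emph{completely anisotropic} if $\one$ is its only connected exact commutative algebra. Every Witt class of non-degenerate categories has a unique representative of this kind \cite{OU}. It need not be semisimple \cite{OU}, so Ocneanu rigidity does not apply to it.

Projectivity provides a substitute. For anisotropic $\cC$ there is nothing to which an equivalence could degenerate. The affine algebraic group $\Autb(\cC)$ then exhausts the projective scheme $\Corr(\cC,\cC)$, and this forces it to be finite. In the non-degenerate case it follows that there are only finitely many indecomposable exact module categories, and in characteristic zero that $\Ext^2_\cC(\one,\one)=0$. Read in the other direction, a continuous symmetry or a single non-zero class in $\Ext^2_\cC(\one,\one)$ produces a non-trivial commutative algebra.

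\subsection{Applications in quantum field theory}

Braided finite tensor categories arise as the chiral data of logarithmic conformal field theories. Extensions of the chiral algebra are described by commutative algebras with trivial twist \cite{HKL}. Bulk theories are described by certain commutative symmetric Frobenius algebras in $\cC\boxtimes\ol\cC$ \cite{FS}. Among connected exact algebras, both having trivial twist and being symmetric Frobenius are closed conditions (Corollary \ref{cor:frob}). So the simple extensions form a projective variety, and so do the Lagrangian bulk algebras. Theorem \ref{thm:rigid} says that, after all possible commutative algebras have been condensed, no continuous symmetry of the chiral data is left.

\subsection{Relation to earlier work}

Continuous families of module categories were found by Etingof and Ostrik for Taft algebras and finite supergroups \cite{EO}. Projective varieties of subcategories are used in the computation of Brauer--Picard groups: a Lagrangian Grassmannian by Bontea and Nikshych \cite{BN}, and a flag variety by Davydov, Etingof and Nikshych \cite{DEN}. These are case-by-case results, and we are not aware of an earlier general statement.

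The last equivalence in \eqref{eq:slogan} depends on the theorem of Coulembier, Stroi\'nski and Tubbenhauer \cite{CST} that exactness means absence of nilpotent ideals. We use the theory of commutative exact algebras of Shimizu and Yadav \cite{SY}, and invariant theory in the forms given by Seshadri \cite{Ses} and King \cite{Ki}. That reducedness can make a moduli problem complete is known from the branchvarieties of Alexeev and Knutson \cite{AK}. Proposition \ref{prop:graph} adapts an argument known in the semisimple case \cite{DNO}. The smoothness argument in Proposition \ref{prop:ext} follows the proof of Cartier's theorem on group schemes.

For fusion categories in characteristic zero our schemes are finite, and the results add nothing to what is known. We do not determine the components of $M(\cC)$, and we do not decide whether an anisotropic category can itself be deformed.

\section{Algebras in finite tensor categories}

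\subsection{Finite tensor categories}

\begin{decl}
The field $k$ is algebraically closed, of arbitrary characteristic unless stated otherwise. Finite tensor categories and tensor functors are understood as in \cite{EGNO}. In particular $\one$ is simple, and tensor functors are exact. For braided $\cC$, we write $\ol\cC$ for $\cC$ with the reversed braiding $\ol c_{X,Y}=c_{Y,X}^{-1}$. Algebras are associative, unital and non-zero.
\end{decl}

We use the following properties of Frobenius--Perron dimensions \cite[\S\S\,3.3, 4.5, 6.2, 6.3]{EGNO}. The map $\FP$ is the only character of the Grothendieck ring that is positive on simple objects, and tensor functors preserve it. Let $F\colon\cC\to\cF$ be a tensor functor with right adjoint $F^r$, and let $\mathrm{Im}\,F$ consist of the subquotients of the objects $F(X)$. Then
\begin{equation}\label{eq:image}
\frac{\FP(\cC)}{\FP(F^r(\one))}=\FP(\mathrm{Im}\,F)\le\FP(\cF).
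\end{equation}
If $F^r(\one)=\one$ and $\FP(\cC)=\FP(\cF)$, then $F$ is an equivalence. One calls $F$ \emph{surjective} if $\mathrm{Im}\,F=\cF$.

A braided category $\cC$ is \emph{non-degenerate} if all its transparent objects are multiples of $\one$. In that case $\cZ(\cC)\simeq\cC\boxtimes\ol\cC$ \cite{Sh}. The Drinfeld centre $\cZ(\cF)$ of any finite tensor category is non-degenerate, of dimension $\FP(\cF)^2$ \cite{EO,Sh}.

\subsection{Exact algebras}

For subobjects $N,N'$ of an algebra we write $NN'$ for the image of $N\otimes N'$ under the product. Ideals are two-sided.

\begin{defn}
An algebra $A$ in a finite tensor category $\cC$ is \emph{exact} if $P\otimes M$ is a projective module for every projective object $P$ and every right $A$-module $M$. It is \emph{simple} if it has no ideals except $0$ and $A$. It is \emph{connected} (haploid in \cite{FFRS}) if $\dim\Hom(\one,A)=1$.
\end{defn}

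\begin{prop}[\cite{CST}]\label{prop:CST}
An algebra in a finite tensor category is exact iff it has no non-zero nilpotent ideal, iff it is a finite product of simple algebras.
\end{prop}

A tensor functor $F\colon\cC\to\cF$ from a braided category is \emph{central} if it is equipped with a lift to a braided functor $\cC\to\cZ(\cF)$.

\begin{prop}[\cite{SY}; see \cite{DMNO} for the semisimple case]\label{prop:SY}
Let $\cC$ be a braided finite tensor category.
\begin{itemize}
\item[(i)] If $L$ is a connected exact commutative algebra in $\cC$, then the category $\cC_L$ of $L$-modules is a finite tensor category. Induction $F_L\colon\cC\to\cC_L$ is a surjective central functor with $F_L^r(\one)=L$.
\item[(ii)] If $F\colon\cC\to\cF$ is a surjective central functor, then $L=F^r(\one)$ is a connected exact commutative algebra. There is a tensor equivalence $\cF\simeq\cC_L$ that identifies $F$ with $F_L$.
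\item[(iii)] If $\cC$ is non-degenerate, then the lift $\cC\to\cZ(\cC_L)$ is an equivalence iff $\FP(L)^2=\FP(\cC)$, iff $\cC_L^\loc$ is trivial. Such an $L$ is called \emph{Lagrangian}.
\end{itemize}
\end{prop}

\begin{lem}\label{lem:basic}
Let $L$ be a commutative algebra in a braided finite tensor category.
\begin{itemize}
\item[(i)] If $L$ is exact, it has no non-zero subobject $N$ with $N^r=0$ for some $r$. If $L$ is not exact, it has a non-zero ideal $I$ with $I^2=0$.
\item[(ii)] If $L$ is exact, then it is connected iff it is simple.
\item[(iii)] If $L$ is connected and exact, then so is every subalgebra, and $\dim\Hom(X,L)\le\FP(X)$ for all $X$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Commutativity gives $NN'=N'N$ for all subobjects. Hence $LN$ is an ideal containing $N$, and $(LN)^r=LN^r$. Now apply Proposition \ref{prop:CST}. For the second claim, take the last non-zero power of a nilpotent ideal.

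(ii) One-sided ideals are two-sided. So a simple $L$ is a simple $L$-module, and $\Hom(\one,L)=\mathrm{End}_L(L)=k$. A product of several simple algebras is not connected.

(iii) A subalgebra is connected, and it is exact by (i). The space $\Hom(X,L)=\Hom_{\cC_L}(F_LX,\one)$ has dimension at most $\FP(F_LX)=\FP(X)$.
\end{proof}

\subsection{Families of categories}

\begin{decl}
$R$ denotes a commutative ring that is finitely generated over a field, over $\mathbb Z$, or over a complete discrete valuation ring. The letter $\Omega$ denotes an algebraically closed field over $R$.
\end{decl}

\begin{defn}\label{def:family}
A \emph{family $\cC$ of braided finite tensor categories} over $R$ consists of an $R$-algebra $H$, a left $H$-module $U$, and an $(H,H\otimes_RH)$-bimodule $T$ that is projective as a right module. All three are finitely generated and projective over $R$. In addition there are bimodule isomorphisms that make the $H$-modules a braided monoidal category with
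\[
X\otimes Y:=T\otimes_{H\otimes_RH}(X\otimes_RY),\qquad \one:=U .
\]
Extension of scalars gives a category $\cC_S$ for every commutative $R$-algebra $S$. We require each \emph{fibre} $\cC_\Omega$ to be a finite tensor category.
\end{defn}

Every braided finite tensor category over $k$ is a family over $R=k$. Indeed, it is the category of finite-dimensional modules over a basic algebra $H$, and its exact tensor product is given by a bimodule $T$ as above. The operations $\boxtimes$ and $\ol{\,\cdot\,}$ extend to families by tensoring the data over $R$ and by reversing the braiding.

Call a discrete valuation ring $O$ over $R$ \emph{admissible} if it is complete, its residue field $\kappa$ is algebraically closed, and $H_K$ is split over its fraction field $K$. Any specialisation of points in a noetherian $R$-scheme is realised by a map from the spectrum of a discrete valuation ring. This ring can be enlarged to an admissible one. Consequently, a function on such a scheme is locally constant as soon as it agrees on the two points of every admissible $\Spec O$ mapping to the scheme.

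\begin{lem}\label{lem:FP}
Let $O$ be admissible and let $X$ be an $H_O$-module that is free of finite rank over $O$. Then $\FP(X_K)=\FP(X_\kappa)$ and $\FP(\cC_K)=\FP(\cC_\kappa)$.
\end{lem}

\begin{proof}
Since $T$ is projective as a right module, the tensor product of two $O$-free modules is $O$-free. The Brauer decomposition map $d\colon[X_K]\mapsto[X_\kappa]$ is therefore a homomorphism of Grothendieck rings. The character $\FP\circ\, d$ is positive on simple objects, so it equals $\FP$.

Let $X_i$ and $X'_j$ be the simple modules over $\kappa$ and $K$, with projective covers $P_i$ and $P'_j$. Write $d[X'_j]=\sum_id_{ji}[X_i]$. By Brauer reciprocity, $P_i$ lifts to a projective $H_O$-module with generic fibre $\bigoplus_jd_{ji}P'_j$. Hence both $\sum_i\FP(X_i)\FP(P_i)$ and $\sum_j\FP(X'_j)\FP(P'_j)$ are equal to $\sum_{i,j}d_{ji}\FP(X_i)\FP(P'_j)$.
\end{proof}

\section{The moduli space of exact algebras}

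In this section $\cC$ is a family over $R$.

\subsection{Algebra structures on a vector space}

Fix $n\ge1$. A commutative algebra in $\cC_S$ with underlying $S$-module $S^n$ is a triple of linear maps
\[
\rho\colon H\otimes S^n\to S^n,\qquad m\colon T\otimes S^n\otimes S^n\to S^n,\qquad \eta\colon U\otimes S\to S^n .
\]
The conditions on them are that $\rho$ is an action, that $m$ is balanced over $H\otimes H$, that $m$ and $\eta$ are $H$-linear, and that associativity, commutativity and the unit axiom hold. Each condition equates two linear maps whose matrix entries are polynomials in those of $\rho,m,\eta$.

The triples therefore form a closed subscheme $Y_n$ of a vector bundle over $\Spec R$. Both the module structure and the product vary over $Y_n$. The group $\GL_n$ acts by change of basis. Its orbits on $Y_n(\Omega)$ are the isomorphism classes of algebras of dimension $n$, and its stabilisers are their automorphism groups.

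Put $\chi=\det^{-1}$ and
\[
\mathcal S=\bigoplus_{r\ge0}\mathcal S_r,\qquad \mathcal S_r=\{f\in R[Y_n]\mid f(gy)=\chi(g)^rf(y)\}.
\]
Let $Y_n^\sst$ be the open set on which some element of positive degree does not vanish. We need the following facts from geometric invariant theory.

\begin{prop}[\cite{Ses,Ki}]\label{prop:GIT}
\begin{itemize}
\item[(i)] $\mathcal S$ and $\mathcal S_0$ are finitely generated over $R$. The map $Y_n\to\Spec\mathcal S_0$ is surjective on geometric points and constant on orbit closures.
\item[(ii)] The map $Y_n^\sst\to\Proj\mathcal S$ is a categorical quotient and is surjective on geometric points. It sends disjoint closed invariant subsets to disjoint closed subsets. Two points of $Y_n^\sst(\Omega)$ have the same image iff their orbit closures meet in $Y_n^\sst$.
\item[(iii)] A point $y\in Y_n(\Omega)$ lies in $Y_n^\sst$ iff $\langle\chi,\lambda\rangle\ge0$ for every one-parameter subgroup $\lambda$ for which $\lim_{t\to0}\lambda(t)y$ exists. If the inequality is strict for all non-trivial such $\lambda$, then $y$ is \emph{stable}: its stabiliser is finite and its orbit is closed in the fibre of $Y_n^\sst$.
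\end{itemize}
\end{prop}

\subsection{Stability}

A one-parameter subgroup $\lambda$ is a grading $L=\bigoplus_iL_i$ of the vector space $L=\Omega^n$, with $\lambda(t)=t^i$ on $L_i$. Put $L^{\ge i}=\bigoplus_{j\ge i}L_j$.

The component of $\rho$ from $L_i$ to $L_l$ is multiplied by $t^{l-i}$. The component of $m$ from $L_i\otimes L_j$ to $L_l$ is multiplied by $t^{l-i-j}$, and the component of $\eta$ in $L_l$ by $t^l$. Hence $\lim_{t\to0}\lambda(t)y$ exists iff every $L^{\ge i}$ is a subobject of $L$ and
\begin{equation}\label{eq:filt}
L^{\ge i}L^{\ge j}\subset L^{\ge i+j},\qquad \eta(U)\subset L^{\ge0}.
\end{equation}
The limit is the associated graded algebra, and
\begin{equation}\label{eq:weight}
\langle\chi,\lambda\rangle=-\sum_i i\,\dim L_i .
\end{equation}

\begin{prop}\label{prop:stable}
A point of $Y_n(\Omega)$ lies in $Y_n^\sst$ iff it is stable, iff the corresponding algebra $L$ is exact.
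\end{prop}

\begin{proof}
Let $L$ be exact, and let $\lambda$ satisfy \eqref{eq:filt}. Then $(L^{\ge1})^r\subset L^{\ge r}$, which is zero for large $r$. So $L^{\ge1}=0$ by Lemma \ref{lem:basic}(i). All weights of $\lambda$ are thus non-positive, and \eqref{eq:weight} is strictly positive unless $\lambda$ is trivial. Hence $L$ is stable.

If $L$ is not exact, choose a non-zero ideal $I$ with $I^2=0$. Let $L_1=I$, and let $L_0$ be a vector space complement. Then \eqref{eq:filt} holds and $\langle\chi,\lambda\rangle=-\dim I<0$. So the point does not lie in $Y_n^\sst$.
\end{proof}

\begin{lem}\label{lem:finite}
$\mathcal S_0$ is finite over $R$. Hence $\Proj\mathcal S$ is projective over $R$.
\end{lem}

\begin{proof}
Let $L\in Y_n(\Omega)$. The unit $\eta$ is injective, because $U_\Omega$ is simple. The filtration with $L^{\ge1}=0$, $L^{\ge0}=\eta(U)$ and $L^{\ge-1}=L$ satisfies \eqref{eq:filt}. Its associated graded algebra is $U\oplus N$, with $N=L/\eta(U)$ and $N^2=0$. By Proposition \ref{prop:GIT}(i), every geometric point of $\Spec\mathcal S_0$ is therefore the image of an algebra of this form.

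We check the valuative criterion. Let $O$ be any discrete valuation ring over $R$, with fraction field $K$, and let $z\colon\mathcal S_0\to K$ be an $R$-algebra map. Over a finite extension $K'$, the point $z$ is the image of some $U\oplus N$. Let $O'\subset K'$ be a discrete valuation ring dominating $O$. Since $H$ is finite over $R$, the module $N$ contains an $H$-stable $O'$-lattice $N'$. The algebra $U_{O'}\oplus N'$ with $N'^2=0$ is an $O'$-point of $Y_n$ lying over $z$. So $z(\mathcal S_0)\subset O'\cap K=O$.

Thus $\Spec\mathcal S_0$ is both proper and affine over $R$, hence finite.
\end{proof}

\subsection{Connected algebras}

It remains to see that a limit of connected algebras is connected. This needs an argument, because $\one$ is not projective in general.

\begin{lem}\label{lem:conn}
The connected algebras form an open and closed subset of $Y_n^\sst$.
\end{lem}

\begin{proof}
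Let $O$ be admissible with uniformiser $t$, and let $L\in Y_n^\sst(O)$. We show that $L_K$ is connected iff $L_\kappa$ is.

The $O$-module $\Hom_H(U,L)$ is free of rank $\dim\Hom(\one,L_K)$. Its reduction modulo $t$ injects into $\Hom(\one,L_\kappa)$. So if $L_\kappa$ is connected, then so is $L_K$.

Suppose that $L_\kappa$ is not connected. It is exact by Proposition \ref{prop:stable}, so by Proposition \ref{prop:CST} and Lemma \ref{lem:basic}(ii) it is a direct sum of two non-zero ideals. Their preimages $I,J\subset L$ satisfy $I+J=L$ and $IJ\subset tL$. Products of ideals commute, so for every $r\ge1$
\[
L=(I+J)^{2r}\subset I^r+J^r,\qquad I^rJ^r\subset t^rL .
\]
The images $I_r$ and $J_r$ of $I^r$ and $J^r$ in $L/t^rL$ therefore have sum $L/t^rL$ and product zero. Their intersection is contained in its own product with $I_r+J_r$, so it vanishes. This gives $L/t^rL=I_r\oplus J_r$.

The reduction of $I_{r+1}$ lies in $I_r$, and that of $J_{r+1}$ lies in $J_r$. Hence the $I_r$-components of $\eta$ form a compatible system. Since $L$ is complete, they define an element $e\in\Hom_H(U,L)$. Modulo $t$, the element $e$ is the unit of one of the two factors of $L_\kappa$. So $e$ and $\eta$ are linearly independent, and $L_K$ is not connected.
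\end{proof}

\subsection{The moduli space}

By a \emph{family of algebras} over an $R$-scheme $S$ we mean a locally free $\mathcal O_S$-module of finite rank, with maps $\rho,m,\eta$ as above. We can now state the first main result.

\begin{thm}\label{thm:moduli}
For every family $\cC$ of braided finite tensor categories over $R$ there is a projective $R$-scheme $M(\cC)$ with the following properties.
\begin{itemize}
\item[(i)] For every $\Omega$, the set $M(\cC)(\Omega)$ is in bijection with the isomorphism classes of connected exact commutative algebras in $\cC_\Omega$. Each such algebra has a finite automorphism group.
\item[(ii)] A family of algebras over $S$ whose geometric fibres are connected and exact determines a morphism $S\to M(\cC)$ compatible with (i). The scheme $M(\cC)$ is universal with this property, that is, it is a coarse moduli space.
\item[(iii)] The functions $\FP(L)$ and $\FP(\cC_\Omega)$ are locally constant on $M(\cC)$.
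\end{itemize}
\end{thm}

\begin{proof}
By Propositions \ref{prop:GIT} and \ref{prop:stable}, the $\Omega$-points of $\Proj\mathcal S$ are the isomorphism classes of exact commutative algebras of dimension $n$, and these have finite automorphism groups. By Lemma \ref{lem:conn} and Proposition \ref{prop:GIT}(ii), the connected ones form an open and closed subscheme $M_n$. It is projective by Lemma \ref{lem:finite}.

If $M_n(\Omega)$ contains a point $L$, then Lemma \ref{lem:basic}(iii) gives
\[
n=\dim\Hom_H(H_\Omega,L)\le\FP(H_\Omega).
\]
The right hand side is locally constant on $\Spec R$ by Lemma \ref{lem:FP}, hence bounded. So only finitely many $M_n$ are non-empty. Their disjoint union $M(\cC)$ is projective and satisfies (i).

For (ii), local trivialisations of a family give local maps to $Y_n^\sst$ that differ by elements of $\GL_n$. Their composites with the quotient map glue. Universality is the statement that the quotient is categorical.

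For (iii), both functions are invariant, and they are locally constant on $Y_n^\sst$ by Lemma \ref{lem:FP}. They descend to locally constant functions by Proposition \ref{prop:GIT}(ii).
\end{proof}

\begin{rem}
The scheme $M(\cC)$ can have any dimension. In characteristic zero, let $W$ be an odd vector space and $\omega\in W\otimes W$. Let $\cC$ be the category of supermodules over $\Lambda(W)$, with the super flip composed with $\exp(\omega)$ as braiding. For $E\subset W^*$, the exterior algebra $\Lambda(E)$, on which $W$ acts by contraction, is simple. It is commutative if $\omega$ vanishes on $E$. Its annihilator in $W$ determines $E$. So the Grassmannians of $\omega$-isotropic subspaces inject into $M(\cC)$.
\end{rem}

\begin{cor}\label{cor:frob}
Let $\cC$ be a ribbon finite tensor category over $k$. The algebras with trivial twist form a closed subset of $M(\cC)$, and so do the symmetric Frobenius algebras.
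\end{cor}

\begin{proof}
The twist acts by a central element of $H$, so $\theta_L=\id$ is a closed condition. By semicontinuity, so is $\Hom(L,\one)\ne0$.

A non-zero $\varepsilon\colon L\to\one$ induces a non-zero module map $L\to L^\vee$. This map is injective because $L$ is a simple module, and hence bijective because both sides have the same length. So $L$ is Frobenius iff $\Hom(L,\one)\ne0$. A commutative Frobenius algebra is symmetric iff its twist is trivial \cite[\S\,2.3]{FFRS}. Now apply Proposition \ref{prop:GIT}(ii).
\end{proof}

\section{Correspondences of tensor categories}

\subsection{Correspondences and equivalences}

\begin{defn}
Let $\cC$ and $\cD$ be braided finite tensor categories. A \emph{correspondence} from $\cC$ to $\cD$ is a connected exact commutative algebra $L$ in $\cC\boxtimes\ol\cD$ with $\FP(L)^2=\FP(\cC)\FP(\cD)$.
\end{defn}

By Theorem \ref{thm:moduli}(iii), the correspondences form a union of connected components of $M(\cC\boxtimes\ol\cD)$. We denote this projective scheme by $\Corr(\cC,\cD)$, and use the same notation for families.

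For non-degenerate $\cC$ and $\cD$, correspondences are the Lagrangian algebras in $\cC\boxtimes\ol\cD$. By Proposition \ref{prop:SY}, one exists iff $\cC\boxtimes\ol\cD$ is a Drinfeld centre. This is the relation of \emph{Witt equivalence} \cite{DMNO,SY,OU}.

Let $L\cap\cC$ be the largest subobject of $L$ of the form $X\boxtimes\one$, and define $L\cap\ol\cD$ likewise. These are subalgebras, so they are connected and exact by Lemma \ref{lem:basic}(iii).

A braided equivalence $\varphi\colon\cC\to\cD$ gives a surjective central functor
\[
F_\varphi\colon\cC\boxtimes\ol\cD\to\cD,\qquad X\boxtimes Y\mapsto\varphi(X)\otimes Y .
\]
We call $L_\varphi:=F_\varphi^r(\one)$ the \emph{graph} of $\varphi$. By \eqref{eq:image} it is a correspondence. For semisimple modular $\cC$ and $\varphi=\id$, it is the trivialising algebra of \cite[\S\,6.3]{FFRS}.

\begin{prop}\label{prop:graph}
The map $\varphi\mapsto L_\varphi$ is a bijection from the isomorphism classes of braided equivalences $\cC\to\cD$ onto the set of points $L\in\Corr(\cC,\cD)$ with $L\cap\cC=\one=L\cap\ol\cD$. This set is open.
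\end{prop}

\begin{proof}
Let $L$ be a correspondence and $\cF=(\cC\boxtimes\ol\cD)_L$. Let $F_1\colon\cC\to\cF$ and $F_2\colon\ol\cD\to\cF$ be the restrictions of $F_L$. Then $F_1^r(\one)=L\cap\cC$ and $F_2^r(\one)=L\cap\ol\cD$.

For $L=L_\varphi$, Proposition \ref{prop:SY}(ii) identifies $F_1$ with $\varphi$ and $F_2$ with the identity. So both intersections are $\one$, and $\varphi\cong F_2^{-1}F_1$ is determined by $L_\varphi$.

Conversely, suppose that both intersections are $\one$. By \eqref{eq:image}, both $\FP(\cC)$ and $\FP(\cD)$ are at most $\FP(\cF)=\sqrt{\FP(\cC)\FP(\cD)}$. So all three are equal, and $F_1$ and $F_2$ are equivalences. Put $\varphi=F_2^{-1}F_1$, and identify $\cF$ with $\cD$ through $F_2$.

Let $\gamma$ denote the half-braidings given by the central structure of $F_L$. The two factors of $\cC\boxtimes\ol\cD$ centralise each other. Using this and naturality, we get
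\[
F_1(c_{X,Y})=\gamma_{F_1X}(F_2\varphi Y)=\gamma_{F_2\varphi Y}(F_1X)^{-1}=(\ol c_{\varphi Y,\varphi X})^{-1}=c_{\varphi X,\varphi Y}.
\]
Thus $\varphi$ is braided. The same identity identifies the tensor structure of $F_L$ with that of $F_\varphi$. Hence $L\cong L_\varphi$.

Finally, let $H$ be the algebra presenting $\cC$. The dimension of $L\cap\cC$ as an $H$-module is $\dim\Hom(H\boxtimes\one,L)$. This is upper semicontinuous in $L$, and it takes its least possible value iff $L\cap\cC=\one$. The same applies to $\ol\cD$.
\end{proof}

\subsection{Module categories}

\begin{cor}\label{cor:modcat}
For every finite tensor category $\cF$ over $k$, the equivalence classes of indecomposable exact $\cF$-module categories are in bijection with the $k$-points of a projective scheme. This scheme is the Lagrangian part of $M(\cZ(\cF))$.
\end{cor}

\begin{proof}
We recall the bijection with Lagrangian algebras, which is \cite[Prop.\,4.8]{DMNO} in the semisimple case.

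By Proposition \ref{prop:SY}, Lagrangian algebras in $\cZ(\cF)$ correspond to pairs $(\cG,a)$, taken up to tensor equivalence of $\cG$. Here $\cG$ is a finite tensor category and $a\colon\cZ(\cF)\to\cZ(\cG)$ is a braided equivalence.

Finite tensor categories with equivalent centres are Morita equivalent \cite[\S\,8.12]{EGNO}, and the Brauer--Picard group of $\cF$ is isomorphic to $\Autb(\cZ(\cF))$ \cite{DN}. Hence each $a$ is induced by an invertible $(\cF,\cG)$-bimodule category, which is unique up to equivalence.

Such bimodule categories, taken up to equivalence of $\cG$, are the indecomposable exact $\cF$-module categories, with $\cG$ recovered as the dual category \cite{EO}. Theorem \ref{thm:moduli} now applies.
\end{proof}

\subsection{Specialisation}

\begin{cor}\label{cor:special}
Let $\cC$ and $\cD$ be families over $R$.
\begin{itemize}
\item[(i)] The points of $\Spec R$ at which the fibre of $\cC$ is completely anisotropic form an open set.
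\item[(ii)] The points at which the fibres of $\cC$ and $\cD$ admit a correspondence form a closed set. In particular, for families with non-degenerate fibres, Witt equivalence is preserved under specialisation.
\item[(iii)] Let $R$ be a complete discrete valuation ring. Suppose that the generic fibres of $\cC$ and $\cD$ are braided equivalent, and that both special fibres are completely anisotropic. Then the special fibres are braided equivalent.
\end{itemize}
\end{cor}

\begin{proof}
A projective morphism is closed. For (i), apply this to the components of $M(\cC)$ on which $\FP(L)>1$. For (ii), apply it to $\Corr(\cC,\cD)$.

In (iii), the graph of the given equivalence is a point of the generic fibre of $\Corr(\cC,\cD)$. So by (ii) the special fibres admit a correspondence $L$. Its two intersections are trivial by anisotropy. By Proposition \ref{prop:graph}, $L$ is a graph.
\end{proof}

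\section{Anisotropic categories}

From now on $\cC$ is a braided finite tensor category over $k$, presented by $(H,U,T)$ with $H$ basic.

\subsection{Autoequivalences}

The group $\Autb(\cC)$ of isomorphism classes of braided autoequivalences is an affine algebraic group \cite{DEN}. We recall the construction, since we need its action on $M(\cC)$.

Let $\tilde G\subset\GL(H)\times\GL(U)\times\GL(T)$ be the closed subgroup that preserves the algebra, module and bimodule structures and the constraints. As $H$ is basic, every linear autoequivalence of $\cC$ is isomorphic to the twist by an automorphism of $H$. So $\tilde G$ maps onto $\Autb(\cC)$. The kernel is the image of the algebraic group $H^\times$, and is therefore closed.

The group $\tilde G$ acts on each $Y_n$ by transport of structure, and this action commutes with $\GL_n$. So $\tilde G$ acts algebraically on $M(\cC)$, and through the first factor on $\Corr(\cC,\cC)$. On points these actions factor through $\Autb(\cC)$, and
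\begin{equation}\label{eq:action}
\psi\cdot L_\varphi=L_{\varphi\psi^{-1}} .
\end{equation}
By Proposition \ref{prop:graph}, the graphs form one free orbit, and this orbit is open. Its closure is a projective variety containing the points of $\Autb(\cC)$ as a dense open subset. The boundary consists of correspondences that meet at least one factor in a non-trivial algebra.

\begin{prop}\label{prop:borel}
\begin{itemize}
\item[(i)] If $\Autb(\cC)$ is infinite, then $\cC$ contains a connected exact commutative algebra different from $\one$.
\item[(ii)] Every finite tensor category is Morita equivalent to a category $\cG$ for which the image of $\Aut(\cG)$ in $\Autb(\cZ(\cG))$ contains a Borel subgroup.
\end{itemize}
\end{prop}

\begin{proof}
Let $\tilde B$ be a Borel subgroup of the identity component of $\tilde G$. Its image $B$ is a Borel subgroup of the identity component of $\Autb(\cC)$. By Borel's fixed point theorem, $\tilde B$ has a fixed point on every non-empty projective variety on which it acts.

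(i) If $\Autb(\cC)$ is infinite, then $B$ is non-trivial. Let $L\in\Corr(\cC,\cC)$ be a fixed point. By \eqref{eq:action}, $L$ is not a graph. So $L\cap\cC$ or $L\cap\ol\cC$ is different from $\one$. Commutativity for $c$ and for $\ol c$ are the same condition, so in either case we obtain the required algebra.

(ii) Take $\cC=\cZ(\cF)$, and let $L$ be a fixed point in the Lagrangian part of $M(\cC)$. Put $\cG=\cC_L$, so that $\cC\simeq\cZ(\cG)$. An autoequivalence $\psi$ with $\psi(L)\cong L$ acts on $L$-modules. The resulting autoequivalence of $\cG$ is compatible with the central functor $F_L$, so it induces $\psi$ on $\cZ(\cG)$.
\end{proof}

\subsection{Second cohomology}

In this subsection $k$ has characteristic zero. Then $\Ext^1_\cC(\one,\one)=0$ \cite[Thm.\,4.4.1]{EGNO}.

For an algebra $B$ in $\cC$, let $\HH^r(B)$ be the cohomology of the Hochschild complex $\Hom(B^{\otimes r},B)$. Fix a non-zero projective object $P$, and put
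\[
A=P\otimes P^\vee,\qquad \sigma(B)=P\otimes B\otimes P^\vee .
\]
These are algebras by means of the evaluation $P^\vee\otimes P\to\one$.

\begin{lem}\label{lem:HH}
\begin{itemize}
\item[(i)] If an algebra $B$ is projective as an object of $\cC$, then all free $B$-modules and free $B$-bimodules are projective.
\item[(ii)] $\HH^r(A)\cong\Ext^r_\cC(\one,\one)$.
\item[(iii)] The cochain map $f\mapsto\id_P\otimes f\otimes\id_{P^\vee}$, with evaluations between neighbouring arguments, induces isomorphisms $\HH^r(A)\cong\HH^r(\sigma(A))$.
\end{itemize}
\end{lem}

\begin{proof}
(i) A module $N$ is a direct summand of the object $N\otimes B$, so it is projective in $\cC$. Short exact sequences of modules or bimodules therefore split in $\cC$, and $\Hom(X,-)$ is exact on them for every $X$.

(ii) By (i), the bar resolution of $A$ is a projective resolution of bimodules. The functor $X\mapsto P\otimes X\otimes P^\vee$ is an equivalence from $\cC$ to the category of $A$-bimodules \cite{EO}, and it sends $\one$ to $A$.

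(iii) Apply the last statement to $P$ and to $P\otimes P$. It follows that $N\mapsto P\otimes N\otimes P^\vee$ is an equivalence from $A$-bimodules to $\sigma(A)$-bimodules. This equivalence takes the bar resolution of $A$ to a projective resolution of $\sigma(A)$. The evaluations define a chain map from the bar resolution of $\sigma(A)$ to this resolution, lifting the identity.
\end{proof}

\begin{prop}\label{prop:ext}
If $\Ext^2_\cC(\one,\one)\ne0$, then $\cC$ has infinitely many inequivalent indecomposable exact module categories.
\end{prop}

\begin{proof}
1) \emph{The deformations of $A$ are unobstructed.}
Let $D$ and $D'$ be the functors of deformations of the products of $A$ and $\sigma(A)$ over local Artinian $k$-algebras, up to equivalence. They are governed by the Hochschild dg Lie algebras, so they have hulls. Their tangent spaces are $\HH^2$ and their obstructions lie in $\HH^3$.

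The cochain map of Lemma \ref{lem:HH}(iii) respects the Gerstenhaber bracket and is a quasi-isomorphism. Hence $\sigma\colon D\to D'$ is smooth and bijective on tangent spaces \cite{Ma}. If $\pi\colon\Spf\Lambda\to D$ is a hull of $D$, then $\sigma\pi$ is a hull of $D'$.

The braiding defines a tensor product of algebras \cite[\S\,3.2]{FFRS}. For any algebra $B$ the maps
\[
c_{P,B}^{-1}\otimes\id\colon\ B\otimes A\to\sigma(B),\qquad \id\otimes c_{B,P^\vee}^{-1}\colon\ A\otimes B\to\sigma(B)
\]
are algebra isomorphisms, by naturality of the braiding. They do not depend on the product of $B$. Identify $A\otimes A$ with $\sigma(A)$ by the first of them. The tensor product of deformations then gives a morphism $\mu\colon D\times D\to D'$. Its restriction to the first factor is $\sigma$, and its restriction to the second is $\sigma$ followed by an automorphism of $D'$.

Lift $\mu\circ(\pi\times\pi)$ through the hull $\sigma\pi$ to a map
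\[
\tilde\mu\colon\Spf\Lambda\times\Spf\Lambda\to\Spf\Lambda .
\]
Both restrictions of $\tilde\mu$ are bijective on tangent spaces, so they are automorphisms. After reparametrising the first factor, we may assume that $\tilde\mu(-,0)=\id$.

For each tangent vector $v$, the map $\tilde\mu(-,v)$ is then a derivation of $\Lambda$, with value $\tilde\mu(0,v)$ at the closed point. These values span the tangent space. By Zariski's lemma \cite[Thm.\,30.1]{Mat}, $\Lambda$ is a power series ring. So $D$ is smooth.

\smallskip
2) \emph{There are infinitely many simple algebra structures on the object $A$.}
Let $X$ be the affine scheme of algebra structures on this object. The automorphism group $\Gamma$ of the object acts on $X$. Let $x\in X$ be the given structure.

An infinitesimal deformation of a unital product has a unique unit. Hence the formal neighbourhood of $x$ maps smoothly to $D$, and its tangent space is the space $Z^2$ of Hochschild $2$-cocycles. By 1), $X$ is smooth at $x$, of dimension $\dim Z^2$.

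The algebra $A$ is simple. Simplicity is an open condition on $X$, because the subobjects of a given dimension form a closed subset of a Grassmannian.

Put $c^r=\dim\Hom(A^{\otimes r},A)$. For a simple structure one has $\HH^0=k$, so the inner derivations form a space of dimension $c^0-1$. The Lie algebra of the stabiliser in $\Gamma$ is the space of all derivations. So the orbit of a simple structure has dimension at most $c^1-c^0+1$.

At $x$ we have $\HH^1(A)=\Ext^1(\one,\one)=0$. So $c^1-c^0+1$ is the dimension of the space of $2$-coboundaries, and
\[
\dim_xX=(c^1-c^0+1)+\dim\Ext^2(\one,\one)>c^1-c^0+1 .
\]
The open set of simple structures is therefore not a finite union of orbits.

\smallskip
3) \emph{They give infinitely many module categories.}
For each simple structure $B$, the module category $\cC_B$ is indecomposable, and it is exact by Proposition \ref{prop:CST}. The algebra $B$ is the internal endomorphism algebra of the free module $B$. This module is projective by Lemma \ref{lem:HH}(i), and its length is at most the length of the object $A$.

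A given module category has only finitely many isomorphism classes of projective objects of bounded length. So it arises from only finitely many of the algebras found in 2).
\end{proof}

\subsection{Rigidity}

Combining these results gives the second main theorem.

\begin{thm}\label{thm:rigid}
Let $\cC$ be a completely anisotropic braided finite tensor category over an algebraically closed field $k$.
\begin{itemize}
\item[(i)] The group $\Autb(\cC)$ is finite.
\item[(ii)] If $\cC$ is non-degenerate, then it has exactly $|\Autb(\cC)|$ indecomposable exact module categories, up to equivalence.
\item[(iii)] If $\cC$ is non-degenerate and $k$ has characteristic zero, then $\Ext^2_\cC(\one,\one)=0$.
\end{itemize}
\end{thm}

\begin{proof}
Part (i) is Proposition \ref{prop:borel}(i).

For (ii), we have $\cZ(\cC)\simeq\cC\boxtimes\ol\cC$. So by Corollary \ref{cor:modcat} the module categories in question are the points of $\Corr(\cC,\cC)$. By anisotropy and Proposition \ref{prop:graph}, each of these points is the graph of a unique element of $\Autb(\cC)$.

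Part (iii) follows from (i), (ii) and Proposition \ref{prop:ext}.
\end{proof}

For non-degenerate $\cC$, the local modules over a maximal connected exact commutative algebra form a non-degenerate and completely anisotropic category, Witt equivalent to $\cC$ \cite{SY,OU}. We thus obtain:

\begin{cor}
In characteristic zero, every non-degenerate braided finite tensor category $\cC$ contains a connected exact commutative algebra $L$ such that $\cC_L^\loc$ has finitely many braided autoequivalences, finitely many indecomposable exact module categories, and $\Ext^1(\one,\one)=\Ext^2(\one,\one)=0$. In particular, every Witt class has a representative with these properties.
\end{cor}

\end{document}
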